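\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Stability of the Milnor--Wood inequality]{Stability of the Milnor--Wood Inequality and Fenchel--Nielsen Coordinates for Non-maximal Representations}
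\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the Toledo invariant of a representation of a closed surface group of genus $g$ into $\Sp(2n,\R)$ fall short of the maximum by $\delta$. We prove that in every pants decomposition at most $2\delta$ pairs of pants are non-maximal, which is sharp. Moreover, the representation can be made maximal by changing it on a subsurface of genus at most $K\delta$, where $K$ is an absolute constant.

As an application, every representation with $\delta\le g-4$ is Anosov on the complement of a single simple closed curve. The same holds for almost every representation of any Toledo invariant. This is a higher rank analogue of the pants decomposition theorem of Gallo, Kapovich and Marden, and it extends Fenchel--Nielsen coordinates to these representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

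\section{Introduction}

\subsection{Maximal and Almost Maximal Representations}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ with fundamental group $\Gamma$. The Toledo invariant of a representation $\rho:\Gamma\to\Sp(2n,\R)$ obeys the Milnor--Wood inequality $|T_\rho|\le n|\chi(\Sigma)|$, and $\rho$ is called \emph{maximal} if $T_\rho=n|\chi(\Sigma)|$. For $n=1$ the maximal representations are the holonomies of hyperbolic structures \cite{Go}. In every rank they are discrete, faithful and Anosov \cite{BIW,BILW}. Strubel \cite{St} described them by Fenchel--Nielsen coordinates, starting from the fact that a maximal representation is maximal on each pair of pants.

In this paper we ask how much of this structure remains when the Toledo invariant is not maximal. For an essential subsurface $S\subset\Sigma$ with $\chi(S)<0$, let $T_\rho(S)$ be the Toledo invariant of $\rho|_{\pi_1(S)}$ in the sense of Burger, Iozzi and Wienhard \cite{BIW}.

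\begin{definition}
The \emph{defect} of $\rho$ on $S$ is $\delta(S):=n|\chi(S)|-T_\rho(S)\ge0$. We call $S$ \emph{maximal} if $\delta(S)=0$, and we write $\delta:=\delta(\Sigma)$.
\end{definition}

The total defect $\delta$ is an even integer, and it is the sum of the defects of the pieces of any pants decomposition. On a pair of pants, however, the defect takes every real value between $0$ and $2n$. So additivity allows $\delta$ to be spread evenly over all $2g-2$ pieces. It gives no geometric information either, since a representation of a pair of pants with arbitrarily small positive defect need not be discrete. Our first result says that the defect cannot be spread out.

\begin{theorem}\label{ThmPants}
Let $\rho:\Gamma\to\Sp(2n,\R)$ be any representation. In every pants decomposition of $\Sigma$, at most $2\delta$ pairs of pants are non-maximal.
\end{theorem}

From this we deduce that the equality case of the Milnor--Wood inequality is stable, uniformly in the genus and the rank.

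\begin{theorem}\label{ThmStable}
There is an absolute constant $K$ with the following property. Let $\rho:\Gamma\to\Sp(2n,\R)$ satisfy $0<K\delta<g$. Then a simple closed curve cuts $\Sigma$ into two subsurfaces $S'$ and $S''$ such that
\begin{enumerate}
\item $S''$ has genus at most $K\delta$, and
\item on $\pi_1(S')$, $\rho$ coincides with a maximal representation of $\Gamma$.
\end{enumerate}
\end{theorem}

To obtain coordinates one also has to control the non-maximal pieces. For a suitable decomposition this is possible. Throughout, \emph{Anosov} means Anosov with respect to the stabilizer of a Lagrangian.

\begin{theorem}\label{ThmAnosov}
Let $\rho:\Gamma\to\Sp(2n,\R)$ satisfy one of the following conditions:
\begin{enumerate}
\item $\delta\le g-4$;
\item $\rho$ lies outside a certain countable union of proper subvarieties of the irreducible variety $\Hom(\Gamma,\Sp(2n,\C))$.
\end{enumerate}
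Then there is a non-separating simple closed curve $c$ such that the restriction of $\rho$ to $\pi_1(\Sigma\setminus c)$ is Anosov. In particular this restriction is discrete and faithful.
\end{theorem}

Case (1) has no genericity assumption, and case (2) has no assumption on the Toledo invariant. The representations with finite centralizer form a manifold which meets every proper subvariety in a null set, and the Anosov property is open. So the conclusion holds on an open dense subset of full measure of this manifold.

An element of $\Sp(2n,\R)$ is \emph{$S$-hyperbolic} if it has no eigenvalue of absolute value $1$.

\begin{corollary}\label{CorFN}
Every representation as in Theorem \ref{ThmAnosov} has a pants decomposition in which all curves are $S$-hyperbolic, all pairs of pants are Anosov, and at most $\delta$ pairs of pants are non-maximal. On each pair of pants it is given by three matrix length parameters, in the normal form of \cite[Section 4]{St}.
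\end{corollary}

\subsection{More on the Defect}
The following examples show how far the statements can be improved. Each is the direct sum of a representation $\rho_1$ into $\SL(2,\R)$ and $n-1$ maximal ones, so all its defects are those of $\rho_1$.

Theorem \ref{ThmPants} is sharp for every even $\delta\le g-1$. Take a pants decomposition with $\delta$ curves that bound $2\delta$ distinct pairs of pants. On these pants use the holonomy of a hyperbolic annulus with one cone point of angle $\pi$, which has defect $1/2$. On the others use hyperbolic structures, and let all geodesic boundaries have length $1$. The pieces glue to a representation into $\PSL(2,\R)$ of even Euler number $2g-2-\delta$, and we let $\rho_1$ be a lift.

The linear bound in Theorem \ref{ThmStable} is optimal up to the value of $K$, because $\delta=\delta(S'')\le2|\chi(S'')|$ holds for every $\rho_1$. Finally, if $\rho_1$ is trivial then $\delta=2g-2$ and no curve is $S$-hyperbolic. So the bound in Theorem \ref{ThmAnosov}(1) is optimal up to a factor of about $2$. We do not know what happens for $g-4<\delta<2g-2$.

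For $\PSL(2,\R)$, the distribution of the Euler number among pairs of pants goes back to Goldman \cite{Go}. Gallo, Kapovich and Marden \cite{GKM} decomposed non-elementary representations into $\PSL(2,\C)$ into Schottky pairs of pants; the exceptions in genus two were determined by Le Fils \cite{LF}. We take from \cite{GKM} the use of high powers of Dehn twists.

The proof of Theorem \ref{ThmPants} compares the Toledo invariant with an integer, the signature of a flat Hermitian bundle. This comparison is due to Meyer \cite{Me}, Atiyah \cite{At}, Barge and Ghys \cite{BG}, and in general to Kim, Pansu and Wan \cite{KPW}. We apply it after multiplying the boundary holonomies by complex numbers of modulus one, which turns the boundary term into Bott's index function \cite{Bott}. The new step is to choose these numbers differently on the two sides of each curve. Theorem \ref{ThmAnosov}(2) uses Herman's subharmonicity argument \cite{He}; see \cite{Sa} for its symplectic form.

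\subsection{Guide for the reader}
Section \ref{SecPrelim} states the known results that we use. In Section \ref{SecIndex} we construct the index function and bound the defect of a pair of pants. Theorems \ref{ThmPants} and \ref{ThmStable} are proved in Sections \ref{SecPants} and \ref{SecGlue}. Section \ref{SecCoord} contains the proofs of Theorem \ref{ThmAnosov} and Corollary \ref{CorFN}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Notations}
We write $G=\Sp(2n,\R)$. A \emph{handle} is a subsurface of genus one with one boundary component. The boundary components of a pair of pants are its \emph{cuffs}. Each curve of a pants decomposition gives two cuffs, whose holonomies are inverse to each other up to conjugacy. The Dehn twist along $d$ is $\tau_d$. Transversality is denoted by $\pitchfork$, and $e(\theta):=e^{2\pi i\theta}$.

\subsection{$S$-hyperbolic Elements and Anosov Representations}\label{SecHyp}
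A matrix $X\in\GL(n,\R)$ is \emph{contracting} if its eigenvalues have absolute value less than $1$. Put $\Delta(X):=\diag(X,(X^\top)^{-1})\in G$. Every $S$-hyperbolic element is conjugate to some $\Delta(X)$ with $X$ contracting. Since $X$ is conjugate to $X^\top$, such an element is conjugate to its inverse.

An element $A\in G$ is $S$-hyperbolic if and only if $\Lambda^nA$ is proximal. In that case $A$ has an attracting Lagrangian $A^+$ and a repelling Lagrangian $A^-$. Up to scalars, $\Lambda^nA^M$ converges as $M\to\infty$ to the rank one projection with image $\Lambda^nA^+$ and kernel $\{w\mid w\wedge\Lambda^nA^-=0\}$. In particular $A^ML\to A^+$ whenever $L\pitchfork A^-$.

\begin{lemma}\label{LemProduct}
Let $A,B$ be $S$-hyperbolic and let $x,y,z\in G$ satisfy $yB^+\pitchfork A^-$ and $zxA^+\pitchfork B^-$. Then $xA^MyB^Mz$ is $S$-hyperbolic for large $M$. Its attracting and repelling Lagrangians converge to $xA^+$ and $z^{-1}B^-$.
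\end{lemma}
\begin{proof}
Up to scalars, its $n$-th exterior power converges to a rank one map. The hypotheses say that this map has non-zero trace. Its image and kernel correspond to $xA^+$ and $z^{-1}B^-$.
\end{proof}

We order eigenvalues by $|\lambda_1|\ge\dots\ge|\lambda_{2n}|$.

\begin{theorem}[{\cite[Prop.~1.2]{KP}, \cite{KLP}}]\label{ThmKP}
A representation $\rho$ of a hyperbolic group into $G$ is Anosov if $\log|\lambda_n/\lambda_{n+1}|(\rho(\gamma))$ is bounded below by a fixed positive multiple of the stable word length of $\gamma$.
\end{theorem}

\subsection{Maximal Representations}
\begin{theorem}[{\cite[Thms.~1, 8, 12 and Prop.~3.2]{BIW}}]\label{ThmBIW}
Let $S$ be a compact oriented surface with $\chi(S)<0$ and let $\rho:\pi_1(S)\to G$.
\begin{enumerate}
\item The defect is non-negative and additive under cutting along essential simple closed curves.
\item If $\rho$ is maximal, there is a left continuous map $\xi$ from the circle to the space of Lagrangians which is equivariant for a finite area hyperbolization of $S$ and sends positively oriented triples to maximal triples.
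\item If $S$ has boundary loops $C_1,\dots,C_m$ with $m\ge1$, and $\tilde\rho$ is a lift to the universal cover of $G$, then $T_\rho(S)=-\sum_j\widetilde{\mathrm{Rot}}(\tilde\rho(C_j))$. Here $\widetilde{\mathrm{Rot}}$ is the real-valued symplectic rotation number.
\end{enumerate}
\end{theorem}

The Lagrangians transverse to a given one, denoted $\infty$, are identified with symmetric matrices. A triple $(Y,Y',\infty)$ is \emph{maximal} if $Y'-Y$ is positive definite.

\begin{theorem}[{\cite[Thms.~1.1.2 and 1.1.3]{St}}]\label{ThmSt}
\begin{enumerate}
\item Let $X_1,X_2,X_3$ be contracting, with $X_3(X_2^\top)^{-1}X_1$ symmetric and positive definite. Then there is a maximal representation of a pair of pants whose cuffs are conjugate to $\Delta(X_1)$, $\Delta(-X_2)$ and $\Delta(X_3)$. Every maximal representation of a pair of pants with $S$-hyperbolic cuffs arises in this way.
\item A maximal representation sends every essential non-peripheral simple closed curve to an $S$-hyperbolic element.
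\end{enumerate}
\end{theorem}

The sign in $\Delta(-X_2)$ is read off from the matrices in \cite{St}: the second generator acts on the Lagrangian $\{(v,v)\}$ by $-(X_2^\top)^{-1}$.

\section{An Inequality for the Defect}\label{SecIndex}
We embed $G$ in $\U(n,n)$ by complexification, so that we can multiply its elements by scalars. The goal of this section is Proposition \ref{PropIndex}. Its ingredients are known in other normalizations \cite{Bott,BG,KPW}, and we include a direct proof.

\subsection{The Souriau Index of a Graph}
Let $\U(n,n)$ preserve $q(v)=|v_+|^2-|v_-|^2$ on $\C^n\oplus\C^n$. The maximal isotropic subspaces of $\C^{2n}\oplus\C^{2n}$ for the form $q(v)-q(w)$ are the graphs of the unitary maps $(v_+,w_-)\mapsto(w_+,v_-)$. So they are parametrized by $\U(2n)$, and $U\pitchfork U'$ if and only if $1$ is not an eigenvalue of $UU'^{-1}$. The graph of $x=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\U(n,n)$ corresponds to
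\[
W(x)=\begin{pmatrix}A-BD^{-1}C&BD^{-1}\\-D^{-1}C&D^{-1}\end{pmatrix},
\qquad \det W(x)=\frac{\det A}{\det D}.
\]
The universal cover of $\U(2n)$ is $\check R=\{(U,t)\mid\det U=e(t)\}$. For $U\pitchfork U'$, write the eigenvalues of $UU'^{-1}$ as $e(s_j)$ with $0<s_j<1$, and put
\[
m\big((U,t),(U',t')\big):=t-t'+\sum_{j=1}^{2n}\Big(\frac12-s_j\Big)\in\Z .
\]
This function is skew-symmetric and locally constant. Up to sign it is half the Souriau index. Its cyclic sum over a pairwise transverse triple is therefore half a Maslov index \cite[Thm.~6.1]{CK}, and so
\begin{equation}\label{EqMaslov}
|m(a,b)+m(b,c)+m(c,a)|\le n .
\end{equation}

Let $\hat U=\{\hat x=(x,t)\mid\det W(x)=e(t)\}$, a connected covering group of $\U(n,n)$. The pairs $(e(\theta)I,0)$ form a central circle in $\hat U$, and we denote them by $e(\theta)$. The action of $\U(n,n)$ on the second copy of $\C^{2n}$ lifts to an action of $\hat U$ on $\check R$. It satisfies $\hat x\cdot o=(W(x),t)$, where $o=(I,0)$, and it preserves $m$ because $\hat U$ is connected.

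If $1$ is not an eigenvalue of $x$, define
\[
F(\hat x):=m(\hat x\cdot o,o).
\]
Then $F$ is locally constant, hence invariant under conjugation, and $F(\hat x^{-1})=-F(\hat x)$. Applying \eqref{EqMaslov} to $(\hat x_2\hat x_1o,\hat x_1o,o)$ gives
\begin{equation}\label{EqF}
|F(\hat x_1)+F(\hat x_2)+F(\hat x_3)|\le n\qquad\text{if }\hat x_3\hat x_2\hat x_1=1,
\end{equation}
whenever the three terms are defined.

\subsection{The Rotation Number as an Average}
Since $|F-t|\le n$ on a dense set, \eqref{EqF} shows that the continuous function $t$ is a quasimorphism of $\hat U$. Hence
\[
\rot(\hat x):=\lim_{k\to\infty}t(\hat x^k)/k
\]
converges uniformly, and $\rot$ is continuous and invariant under conjugation. On $G$ we have $D=\bar A$. So there $\rot$ is the symplectic rotation number \cite{BG}, normalized so that for $n=1$ it is the translation number on the projective line. The embedding of $G$ depends on the choice of a sign for $q$. We choose it so that Theorem \ref{ThmBIW}(3) reads, for a pair of pants $P$,
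\begin{equation}\label{EqT}
T_\rho(P)=\rot(\hat x_1)+\rot(\hat x_2)+\rot(\hat x_3),
\end{equation}
where the $\hat x_j$ are lifts of the holonomies of the cuffs with $\hat x_3\hat x_2\hat x_1=1$.

\begin{lemma}\label{LemMean}
For all $\hat x\in\hat U$ we have $\int_0^1F(e(\theta)\hat x)\,d\theta=\rot(\hat x)$.
\end{lemma}
\begin{proof}
The left side is continuous in $\hat x$ by dominated convergence. Both sides are invariant under conjugation, additive under orthogonal sums, and increase by $1$ when $t$ is replaced by $t+1$. Elements with distinct eigenvalues are dense. Each of them is conjugate to an orthogonal sum of elements of $\U(1,1)$ of the two types below. So it suffices to check these types, for one lift each.

Let $x=\diag(e(a),e(b))$. Then $W(e(\theta)x)=\diag(e(a+\theta),e(-b-\theta))$, so each term $\frac12-s_j$ has mean zero and the left side equals $t$. So does the right side, since $t$ is additive on diagonal elements.

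Let $x=e(a)\left(\begin{smallmatrix}\cosh r&\sinh r\\ \sinh r&\cosh r\end{smallmatrix}\right)$ with $r\ne0$ and $t=0$. All powers of $\hat x$ have $t=0$, so $\rot(\hat x)=0$. The matrix $W(e(\theta)x)$ has determinant $1$, so $s_1+s_2=1$ and $F(e(\theta)\hat x)=0$.
\end{proof}

\subsection{The Index Function}
\begin{definition}
The \emph{index function} of $x\in G$ is
\[
\phi_x(\theta):=F(e(\theta)\hat x)-\rot(\hat x).
\]
It is defined for all but finitely many $\theta\in\R/\Z$, and it depends only on the conjugacy class of $x$. We call $x$ \emph{balanced} if $\phi_x\equiv0$, and \emph{unbalanced} otherwise.
\end{definition}

\begin{proposition}\label{PropIndex}
\begin{enumerate}
\item We have $\phi_x(\theta)+\phi_{x^{-1}}(-\theta)=0$.
\item $S$-hyperbolic elements are balanced.
\item If $x$ is unbalanced, there are two adjacent open intervals $I,I'$ such that $\phi_x(\theta)+\phi_{x^{-1}}(-\theta')\ge1$ for all $\theta\in I$ and $\theta'\in I'$.
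\item Let $x_1,x_2,x_3$ be the holonomies of the cuffs of a pair of pants $P$. Let $\theta_1+\theta_2+\theta_3=0$, with $\theta_j$ in the domain of $\phi_{x_j}$. Then
\[
\delta(P)-\phi_{x_1}(\theta_1)-\phi_{x_2}(\theta_2)-\phi_{x_3}(\theta_3)
\]
is a non-negative integer.
\end{enumerate}
\end{proposition}
\begin{proof}
Both $F$ and $\rot$ change sign under inversion, which gives (1). The function $\phi_x$ is locally constant, its values differ by integers, and it has mean zero by Lemma \ref{LemMean}. If $x$ is $S$-hyperbolic, then $\phi_x$ is defined on the whole circle and so vanishes. If $x$ is unbalanced, then $\phi_x$ is not constant, so it jumps by at least $1$ somewhere. Take $I$ and $I'$ on the two sides of the jump and use (1). Finally, by \eqref{EqT} the number in (4) equals $n-\sum_jF(e(\theta_j)\hat x_j)$, and \eqref{EqF} applies.
\end{proof}

\section{Pants Decompositions}\label{SecPants}
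Fix $\rho$ and a pants decomposition. We call a curve or a cuff balanced if its holonomy is. Let $u(P)$ be the number of unbalanced cuffs of $P$, and put
\[
w(P):=\begin{cases}\delta(P)&\text{if }u(P)=0,\\ 1/2&\text{if }u(P)\in\{1,3\},\\ 1&\text{if }u(P)=2.\end{cases}
\]

\begin{proposition}\label{PropWeights}
We have $\sum_Pw(P)\le\delta$.
\end{proposition}

We prove this in Section \ref{SecWeights}, after deriving two consequences.

\begin{proof}[Proof of Theorem \ref{ThmPants}]
If $u(P)=0$, then $\delta(P)$ is an integer by Proposition \ref{PropIndex}(4). So every non-maximal $P$ has $w(P)\ge1/2$.
\end{proof}

\begin{corollary}\label{CorHandles}
Among any $g-2$ disjoint handles in $\Sigma$, at most $\delta$ are non-maximal.
\end{corollary}
\begin{proof}
The complement of the handles has positive genus. By placing them between consecutive parallel copies of a non-separating curve, we obtain a pants decomposition in which each handle $H$ is formed by one pair of pants $P_H$, and the adjacent pairs of pants $P_H'$ are pairwise distinct. Let $H$ be non-maximal. If $\partial H$ is unbalanced, then $w(P_H)$ and $w(P'_H)$ are both at least $1/2$. Otherwise $u(P_H)\in\{0,2\}$ and $w(P_H)\ge1$. In both cases $w(P_H)+w(P_H')\ge1$.
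\end{proof}

\subsection{Proof of Proposition \ref{PropWeights}}\label{SecWeights}
We will assign angles to cuffs so that they sum to zero on each pair of pants, and then add the inequalities of Proposition \ref{PropIndex}(4). The \emph{contribution} of a curve is the sum of the values of $\phi$ on its two cuffs. A balanced curve contributes $0$. An unbalanced curve contributes $0$ if its two angles are opposite, and at least $1$ if they are chosen as in Proposition \ref{PropIndex}(3).

\medskip
\noindent\emph{Case 1: some curve is balanced.}
Let $E$ be the number of unbalanced curves and $N$ the number of pairs of pants with $u=3$. Since $2E=\sum u(P)$, we have $\sum_{u(P)>0}w(P)=E-N$. So we must show that
\begin{equation}\label{EqEN}
\sum_{u(P)>0}\delta(P)\ge E-N .
\end{equation}

The dual graph is connected and has a vertex with $u<3$. For each $P$ with $u(P)=3$, choose one of its curves which leads strictly closer to the set $\{u<3\}$, and call it the \emph{exit} of $P$. The exits are $N$ distinct unbalanced curves. We assign angles in three steps.

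First, on each of the other $E-N$ unbalanced curves, choose the two angles as in Proposition \ref{PropIndex}(3). These are independent parameters ranging over open intervals.

Second, treat the pairs of pants with $u=3$ in order of decreasing distance from $\{u<3\}$. When we reach $P$, its two cuffs other than the exit already carry angles. Give the exit cuff the angle that makes the sum on $P$ zero, and give the other cuff of that curve the opposite angle.

Third, on each $P$ with $u(P)\in\{1,2\}$, use a balanced cuff to make the sum zero. If there is a second balanced cuff, its angle is a further free parameter.

Up to sign, every angle is the sum of a non-empty set of parameters. So for generic parameters all angles lie in the domains of the index functions. Exits and balanced curves contribute $0$, and each of the remaining $E-N$ curves contributes at least $1$. This proves \eqref{EqEN}.

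\medskip
\noindent\emph{Case 2: all curves are unbalanced.}
Now $\sum w(P)=g-1$. Choose a spanning tree of the dual graph, and let $c_0,\dots,c_{g-1}$ be the curves outside it. On one cuff of $c_0$ choose an angle $\theta_0$ in the domain of the index function. On each of $c_1,\dots,c_{g-1}$ choose angles $\theta,-\theta'$ as in Proposition \ref{PropIndex}(3), with $|\theta-\theta'|<\varepsilon$.

Root the tree at the pair of pants containing the other cuff of $c_0$. Use the edges towards the root as exits and propagate the angles as in Case 1, again for generic parameters. At the root, make the sum zero with the remaining cuff of $c_0$. The sum of all angles is zero, and the two angles of each tree edge cancel. So this last angle is within $g\varepsilon$ of $-\theta_0$. For small $\varepsilon$, the curve $c_0$ therefore contributes $0$. The tree edges contribute $0$ as well, and hence $\delta\ge g-1$. \qed

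\section{Gluing}\label{SecGlue}
For Theorem \ref{ThmStable} we need the maximal pairs of pants to form a large connected subsurface, and we need to close this subsurface up. We begin with the second task.

\subsection{Surfaces with One Boundary Component}
Write $\Sigma_{k,1}$ for the surface of genus $k$ with one boundary component.

\begin{lemma}\label{LemFill}
Let $k\ge1$ and let $x\in G$ be $S$-hyperbolic. Then $x$ is the boundary holonomy of a maximal representation of $\pi_1(\Sigma_{k,1})$ if and only if $x$ is conjugate to $\Delta(-Y)$ with $Y$ contracting and $\det Y>0$. In particular this property does not depend on $k$.
\end{lemma}
\begin{proof}
For an $S$-hyperbolic element, consider the sign of its determinant on its attracting Lagrangian. This sign is unchanged by conjugation and inversion. Suppose $x$ is such a boundary holonomy, and cut $\Sigma_{k,1}$ into $2k-1$ pairs of pants. By Theorem \ref{ThmSt}, all cuffs are $S$-hyperbolic and the three signs on each pair of pants have product $(-1)^n$. Interior curves occur twice and $2k-1$ is odd. So $x$ has sign $(-1)^n$, as claimed.

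Conversely let $Y$ be given, and first let $k=1$. Choose $\lambda>0$ with $\det(\lambda Y)=1$. Every element of $\SL(n,\R)$ is a commutator in $\GL(n,\R)$ \cite{Th}, so $\lambda Y^\top=P^{-1}QPQ^{-1}$ for some $P,Q$. For small $\varepsilon>0$ the matrices
\[
X_1=\varepsilon P^\top,\qquad X_2=Y,\qquad X_3=\varepsilon QPQ^{-1}
\]
are contracting, and $X_3(X_2^\top)^{-1}X_1=\lambda\varepsilon^2PP^\top$. Theorem \ref{ThmSt}(1) gives a maximal pair of pants. Its cuff $\Delta(X_3)$ is conjugate to $\Delta(X_1)^{-1}$, so we can glue these two cuffs and obtain a maximal handle.

For $k>1$ take $X_1=-\varepsilon I$, $X_2=Y$ and $X_3=-\varepsilon Y^\top$. By induction we can attach maximal representations of $\Sigma_{1,1}$ and $\Sigma_{k-1,1}$ to the first and third cuff.
\end{proof}

\subsection{Proof of Theorem \ref{ThmStable}}
We use an expander as gluing graph. There is $\eta>0$ such that for every $g\ge2$ there is a connected trivalent graph on $2g-2$ vertices in which every set $A$ of at most $g-1$ vertices has at least $\eta|A|$ outgoing edges. For large $g$ this is \cite{Bol}, and for the finitely many remaining $g$ any connected trivalent graph will do. Put $K=5+3/\eta$, and take a pants decomposition with this dual graph.

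Delete the non-maximal vertices. By Theorem \ref{ThmPants} there are at most $2\delta$ of them, and they meet at most $6\delta$ edges. The remaining components with at most $g-1$ vertices therefore contain at most $6\delta/\eta$ vertices in total. Since $g>K\delta$, there is a further component. It is unique, as it contains more than half of the vertices. So it defines a connected maximal subsurface $S$ with
\[
|\chi(S)|\ge2g-2-2\delta-6\delta/\eta
\]
and with at most $6\delta$ boundary components. The genus $m$ of $S$ thus satisfies $m\ge g-(K-1)\delta>1$.

Choose $S'\subset S$ of genus $m-1$ with one boundary curve $c$. Its complement $S''$ in $\Sigma$ has genus $g-m+1$, which lies between $1$ and $K\delta$. The subsurface $S'$ is maximal, and $\rho(c)$ is $S$-hyperbolic because $c$ is non-peripheral in $S$. Since $\rho(c)^{-1}$ is conjugate to $\rho(c)$, Lemma \ref{LemFill} provides a maximal representation of $\pi_1(S'')$ with boundary holonomy $\rho(c)^{-1}$. Gluing it to $\rho|_{\pi_1(S')}$ gives a maximal representation of $\Gamma$. \qed

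\section{Coordinates for Non-maximal Representations}\label{SecCoord}

\subsection{A Criterion}
Let $h$ be a non-separating simple closed curve. We put the base point on $h$ and regard $h$ as an element of $\Gamma$. An \emph{arc} is a simple essential arc with endpoints on $h$ and interior disjoint from $h$. An arc $\alpha$ is \emph{non-separating} if $\Sigma\setminus(h\cup\alpha)$ is connected. It determines an element of $\Gamma$ up to powers of $h$ on both sides.

Suppose that $\rho(h)$ is $S$-hyperbolic, with attracting and repelling Lagrangians $L^\pm$. We call $\alpha$ \emph{transverse} for $\rho$ if $\rho(\alpha)L^\pm\pitchfork L^\pm$ for all four choices of signs.

\begin{lemma}\label{LemCurve}
There is a non-separating simple closed curve $c$, in minimal position with $h$, such that $c\cup h$ cuts $\Sigma$ into discs and every arc disjoint from $c$ is non-separating.
\end{lemma}
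\begin{proof}
The surface $\Sigma$ cut along $h$ is obtained from a $(4g-2)$-gon by identifying opposite sides and removing small discs around the two resulting vertices. Each of the $2g-1$ sides joins the two boundary components, so it is non-separating. A diagonal is non-separating too: the sides on its shorter part are glued to sides on the other part.

Reglue the boundary so that the sides join up to a multicurve $c_0$. It always crosses $h$ in the same direction, so it is in minimal position with $h$. Non-separating curves are dense in the space of projective measured laminations, because the mapping class group acts minimally on this space \cite{FLP}. If a simple closed geodesic $c$ is close enough to $c_0$, then $c\setminus h$ contains a parallel copy of every side. Then $c\cup h$ cuts $\Sigma$ into discs, and every arc disjoint from $c$ is isotopic to a side or a diagonal.
\end{proof}

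Fix such a curve $c$, and let $\mathcal A$ be the finite set of isotopy classes of arcs disjoint from $c$.

\begin{proposition}\label{PropCrit}
Suppose that $\rho(h)$ is $S$-hyperbolic and that all arcs in $\mathcal A$ are transverse for $\rho$. Then $\rho\circ\tau_h^N$ is Anosov on $\pi_1(\Sigma\setminus c)$ for large $N$.
\end{proposition}
\begin{proof}
Fix a hyperbolic metric for which $h$ and $c$ are geodesics. A non-trivial $\gamma\in\pi_1(\Sigma\setminus c)$ is represented by a closed geodesic which does not cross $c$. The curve $h$ cuts it into $s$ segments. Each lies in one of finitely many compact convex polygons, so $s$ is at least a fixed multiple of the length of $\gamma$. Sliding the endpoints of the segments along $h$ to the base point, we see that $\tau_h^N(\gamma)$ is conjugate to
\[
u_1h^{\pm N}u_2h^{\pm N}\cdots u_sh^{\pm N}.
\]
Here the $u_j$ represent arcs in $\mathcal A$ and belong to a finite set $\mathcal U\subset\Gamma$ independent of $\gamma$ and $N$.

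In $\mathbb P(\Lambda^n\R^{2n})$, the finitely many points $\rho(u)L^\pm$ with $u\in\mathcal U$ avoid the repelling hyperplanes of $\rho(h)$ and $\rho(h)^{-1}$, by transversality. Choose small closed balls around them which still avoid these hyperplanes. For large $N$, the map $\rho(uh^{\pm N})$ sends each of these balls into the ball around $\rho(u)L^\pm$, with derivative of norm at most $1/2$. So the product above has a fixed point at which its derivative has norm at most $2^{-s}$. This gives $|\lambda_n/\lambda_{n+1}|\ge2^s$ for $\rho(\tau_h^N\gamma)$. Geodesic length is comparable to stable word length in $\pi_1(\Sigma\setminus c)$, so Theorem \ref{ThmKP} applies.
\end{proof}

\subsection{Representations of Small Defect}
We use maximal handles to produce transversality.

\begin{lemma}\label{LemGeneric}
Let $H$ be a maximal handle, and let $a_1,a_2,\ldots\in\pi_1(H)$ represent pairwise non-isotopic non-separating simple closed curves. Then any Lagrangian $L$ is transverse to $\rho(a_j)^+$ and $\rho(a_j)^-$ for all but finitely many $j$.
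\end{lemma}
\begin{proof}
Let $\xi$ be the map of Theorem \ref{ThmBIW}(2). We claim that $\xi(p)\pitchfork L$ for all but at most $n$ points $p$. Let $p_0,p_1,\dots,p_s$ be in cyclic order. Take as $\infty$ a Lagrangian transverse to $L$ and close to $\xi(p_0)$. Then $L$ is a symmetric matrix, and $\xi(p_1),\dots,\xi(p_s)$ is a strictly increasing sequence of symmetric matrices. Each of the $n$ ordered eigenvalues of $\xi(p_i)-L$ increases strictly with $i$, so it vanishes at most once. This proves the claim.

Each $\rho(a_j)$ is $S$-hyperbolic by Theorem \ref{ThmSt}(2). By the claim there is a point $p$ with $\xi(p)\pitchfork\rho(a_j)^-$ whose iterates under $a_j$ approach the attracting fixed point $a_j^+$ from the left. Left continuity gives $\xi(a_j^+)=\rho(a_j)^+$, and likewise $\xi(a_j^-)=\rho(a_j)^-$. The points $a_j^\pm$ are pairwise distinct, so the lemma follows from the claim.
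\end{proof}

\begin{lemma}\label{LemArc}
Suppose that $\delta\le g-4$ and that $\rho(h)$ is $S$-hyperbolic. For every non-separating arc $\alpha$ there is a simple closed curve $d$, disjoint from $h$, such that $\alpha$ is transverse for $\rho\circ\tau_d^N$ for all large $N$.
\end{lemma}
\begin{proof}
The surface $\Sigma\setminus(h\cup\alpha)$ is connected of genus at least $g-2$. By Corollary \ref{CorHandles} it contains two disjoint maximal handles $H$ and $H'$. Choose a simple closed curve $d_0$ which is disjoint from $h$, crosses $\alpha$ once, and meets each of $H$ and $H'$ in one essential arc.

There are infinitely many isotopy classes of simple closed curves $a\subset H$ and $b\subset H'$ crossing $d_0$ exactly once. For such curves, $d=\tau_a^M\tau_b^M(d_0)$ is again disjoint from $h$ and crosses $\alpha$ once. With suitable orientations and base paths,
\[
\rho(d)=xA^MyB^Mz,\qquad \rho(\tau_d^N\alpha)=v\,\rho(d)^N\,v' .
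\]
Here $A=\rho(a)$ and $B=\rho(b)$, with $a\in\pi_1(H)$ and $b\in\pi_1(H')$ based at the points where $d_0$ enters the handles. The elements $x,y,z,v,v'\in G$ do not depend on $a$, $b$, $M$ or $N$.

By Lemma \ref{LemGeneric} we can first choose $b$ such that $z^{-1}B^-\pitchfork v'L^\pm$, and then choose $a$ such that
\[
yB^+\pitchfork A^-,\qquad zxA^+\pitchfork B^-,\qquad vxA^+\pitchfork L^\pm .
\]
By Lemma \ref{LemProduct}, for large $M$ the element $\rho(d)$ is $S$-hyperbolic, with $\rho(d)^-\pitchfork v'L^\pm$ and $v\rho(d)^+\pitchfork L^\pm$. As $N\to\infty$, both Lagrangians $v\rho(d)^Nv'L^\pm$ converge to $v\rho(d)^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAnosov}(1)]
By Corollary \ref{CorHandles} there is a maximal handle. Let $h$ be a non-separating curve in it, so that $\rho(h)$ is $S$-hyperbolic. It remains to make all arcs of $\mathcal A$ transverse simultaneously.

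Let $\mathcal M$ be the group of mapping classes supported away from $h$. It acts by polynomial automorphisms on the real algebraic set $\{\rho'\in\Hom(\Gamma,G)\mid\rho'(h)=\rho(h)\}$. Let $Z$ be the Zariski closure of the orbit of $\rho$. Let $\mathcal M_0$ be the normal subgroup of finite index which preserves each irreducible component of $Z$, and let $Z_0$ be the Zariski closure of the $\mathcal M_0$-orbit of $\rho$. Then $Z_0$ lies in one component of $Z$, and finitely many translates of $Z_0$ cover $Z$. Hence $Z_0$ is irreducible.

For $\alpha\in\mathcal A$, transversality is the non-vanishing of a polynomial $f_\alpha$ in $\rho'$, namely a product of four determinants. Lemma \ref{LemArc}, with $N$ divisible by the index of $\mathcal M_0$, shows that $f_\alpha$ does not vanish identically on $Z_0$. By irreducibility, neither does $\prod_\alpha f_\alpha$. So there is $\psi\in\mathcal M_0$ such that all arcs of $\mathcal A$ are transverse for $\rho\circ\psi$. By Proposition \ref{PropCrit}, $\rho$ is Anosov on the complement of $\psi\tau_h^N(c)$ for large $N$.
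\end{proof}

\subsection{Generic Representations}
Without a maximal handle, the main difficulty is to find one $S$-hyperbolic simple closed curve.

\begin{lemma}\label{LemHerman}
Let $J$ be a compatible complex structure on a symplectic vector space of dimension $2r$, and let $y$ be a symplectic map which does not commute with $J$. Then $y\exp(\theta J)$ has an eigenvalue of absolute value greater than $1$ for some $\theta$.
\end{lemma}
\begin{proof}
With respect to the eigenspaces of $J$ we have $y=\left(\begin{smallmatrix}A&B\\ \bar B&\bar A\end{smallmatrix}\right)$, with $AA^*=I+BB^*$ and $B\ne0$. So $|\det A|>1$. The polynomial $p_k(z)=\tr\Lambda^r\big(y\diag(I,zI)\big)^k$ satisfies $p_k(0)=(\det A)^k$. If the lemma failed, we would have $|p_k|\le\binom{2r}{r}$ on the unit circle for all $k$. This contradicts the maximum principle.
\end{proof}

Let $x\in G$ have distinct eigenvalues $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$. Write $\R^{2n}=V_+\oplus V_0\oplus V_-$ for the parts belonging to eigenvalues of absolute value $>1$, $=1$ and $<1$. The space $V_0$ is a sum of symplectic planes on which $x$ acts by rotations. These rotations lie in a maximal compact torus of $\Sp(V_0)$, and this torus contains a unique compatible complex structure $J$. We write $y\in G$ in blocks with respect to the three summands.

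\begin{definition}
The pair $(x,y)$ is \emph{generic} if $\lambda_1,\dots,\lambda_n$ are multiplicatively independent and the following holds.
\begin{enumerate}
\item If $V_0=0$, then $yV_\pm\pitchfork V_\pm$ for all four choices of signs.
\item If $V_0\ne0$, then $y_{--}$ is invertible and $y_0:=y_{00}-y_{0-}y_{--}^{-1}y_{-0}$ does not commute with $J$.
\end{enumerate}
\end{definition}

The map $y_0$ is symplectic. Indeed, for $v\in V_0$ there is a unique $w\in V_-$ with $y(v+w)\in V_+\oplus V_0$, and $y_0v$ is the $V_0$-component of this vector. The claim follows because $V_+$ and $V_-$ are isotropic and orthogonal to $V_0$.

For fixed $x$, conditions (1) and (2) hold outside a proper algebraic subset of $G$. For (2) one sees this by taking $y\in\Sp(V_0)$. So the pairs violating them form a semialgebraic set with empty interior. Repeated eigenvalues, and each multiplicative relation, also confine $x$ to a proper algebraic subset. Hence all non-generic pairs lie in a countable union of proper subvarieties of $\Sp(2n,\C)^2$.

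\begin{proof}[Proof of Theorem \ref{ThmAnosov}(2)]
Let $h$ be a non-separating simple closed curve and $\alpha$ a non-separating arc. A neighbourhood of $h\cup\alpha$ is a handle or a pair of pants, and its complement is connected. The surface $\Sigma$ retracts onto this neighbourhood: collapse handles of the complement to obtain its double, and fold. Therefore $\rho\mapsto(\rho(h),\rho(\alpha))$ maps $\Hom(\Gamma,\Sp(2n,\C))$ onto $\Sp(2n,\C)^2$. The former variety is irreducible \cite{Li}. There are countably many pairs $(h,\alpha)$. So outside a countable union of proper subvarieties, all pairs $(\rho(h),\rho(\alpha))$ are generic. Let $\rho$ have this property.

Choose $h$ such that $k=\dim V_+$ is as large as possible for $x=\rho(h)$. Suppose that $V_0\ne0$. Let $b$ be a simple closed curve crossing $h$ once, and put $y=\rho(b)$. By Lemma \ref{LemHerman} there is $\theta$ such that $y_0^{-1}\exp(\theta J)$ has an eigenvalue of absolute value greater than $1$. By multiplicative independence, $x^N|_{V_0}\to\exp(\theta J)$ along some sequence $N\to\infty$.

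The characteristic polynomial of $y^{-1}x^N$ is $\det(\lambda y-x^N)$. Multiply the $V_+$-block row of this matrix on the left by $-x^{-N}|_{V_+}$. Along our sequence the determinant then converges to
\[
\det\begin{pmatrix}\lambda y_{00}-\exp(\theta J)&\lambda y_{0-}\\ \lambda y_{-0}&\lambda y_{--}\end{pmatrix}
=\lambda^k\det(y_{--})\det\big(\lambda y_0-\exp(\theta J)\big),
\]
a polynomial of degree $2n-k$. So $k$ eigenvalues of $y^{-1}x^N$ tend to infinity, $k$ tend to zero, and the others tend to the eigenvalues of $y_0^{-1}\exp(\theta J)$. Thus for some $N$, more than $k$ eigenvalues have absolute value greater than $1$. But $b^{-1}h^N$ is a non-separating simple closed curve, which contradicts the choice of $h$.

Hence $\rho(h)$ is $S$-hyperbolic. By genericity all arcs in $\mathcal A$ are transverse, and Proposition \ref{PropCrit} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFN}]
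Take any pants decomposition containing the curve $c$ of Theorem \ref{ThmAnosov}. Its pairs of pants give quasiconvex subgroups of $\pi_1(\Sigma\setminus c)$. So they are Anosov and all cuffs are $S$-hyperbolic. By Proposition \ref{PropIndex} the defects of the pairs of pants are integers, so at most $\delta$ of them are non-zero.

Let $c_1,c_2,c_3$ be the images of the standard generators of one pair of pants. The attracting Lagrangians $c_1^+$, $c_2^+$, $c_3^+$ and $c_1c_3^+$ are values of the Anosov boundary map at four distinct points, so they are pairwise transverse. After a conjugation, this is the hypothesis under which the first proposition of \cite[Section 4]{St} expresses $c_1,c_2,c_3$ in terms of three length parameters.
\end{proof}

\end{document}
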